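\documentclass[12pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{trm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem*{mtrm}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\begin{document}
\begin{center}
\textbf{\LARGE On the Gromov-Hausdorff Limits of Closed\\[0.2cm] Manifolds with Almost Non-Positive Curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We describe the Gromov-Hausdorff limits of length spaces homeomorphic to a fixed closed smooth manifold of dimension at least three. We prove that each of them is a limit of Riemannian metrics on that manifold whose upper sectional curvature bounds tend to zero. In particular, every closed manifold of dimension at least three carries metrics with $\sec\le1$ and arbitrarily small diameter. This extends theorems of Gromov and Bavard from dimension three to all higher dimensions.
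\end{abstract}

\section{Introduction}
Length metrics on a fixed compact surface can degenerate only in restricted ways. Dott showed that their Gromov-Hausdorff limits are at most $2$-dimensional and arise from generalized cactoids by finitely many point identifications \cite{Dot24a,Dot24b}. In higher dimensions there is much more freedom. If a closed smooth manifold $M$ of dimension at least three maps onto a compact length space $X$ with connected fibers, then $X$ is a limit of Riemannian metrics on $M$ by a theorem of Ferry and Okun \cite{FO95}.

Two questions arise. Which spaces are limits of metrics on $M$? And how many of them remain if we impose an upper bound on the sectional curvature? The second question is already delicate when the limit is a point. Gromov discovered that the $3$-sphere carries metrics with $\sec\le1$ and arbitrarily small diameter \cite{Gro78,BG88}, and Bavard proved the same for closed orientable $3$-manifolds \cite{Bav87}. We show that there is no obstruction in any higher dimension.

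Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge3$.

\begin{trm}\label{trm_small}
For every $\eps>0$ there is a Riemannian metric on $M$ with $\sec\le\eps$ and $\diam\le\eps$.
\end{trm}

Such metrics can also have any prescribed shape:

\begin{trm}\label{trm_dense}
Let $d$ be a length metric inducing the topology of $M$, and let $\eps>0$. Then there is a Riemannian metric $g$ on $M$ with $\sec\le\eps$ and $|d_g-d|\le\eps$ on $M\times M$.
\end{trm}

The description of all limits requires one definition.

\begin{defi}
A compact length space $X$ is \emph{$\pi_1$-dominated} by $M$ if for every $r>0$ it has a finite cover by connected open sets of diameter less than $r$ whose nerve receives a $\pi_1$-surjective map from $M$.
\end{defi}

\begin{mtrm}
For a compact length space $X$ the following conditions are equivalent:
\begin{itemize}
\item[1)] $X$ is a Gromov-Hausdorff limit of length spaces homeomorphic to $M$.
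\item[2)] $X$ is the Gromov-Hausdorff limit of a sequence $(M,g_k)$ of Riemannian manifolds with $\sec_{g_k}\le 1/k$.
\item[3)] $X$ is $\pi_1$-dominated by $M$.
\end{itemize}
\end{mtrm}

For a simply connected $X$ all the nerves above are simply connected. Hence:

\begin{cor}
Every simply connected compact length space, for example the Hilbert cube with a length metric, is a limit of Riemannian metrics $g_k$ on $M$ with $\sec_{g_k}\le1/k$.
\end{cor}

The equivalence of 1) and 3) is a modest addition to the work of Ferry and Okun \cite{FO95} and Walsh \cite{Wal75}. The substance of the theorem is the curvature bound in 2). We know of no earlier proof of Theorem \ref{trm_small} for arbitrary manifolds in any dimension above three. We recall that Galaz-Garc\'ia and Tuschmann have worked on higher-dimensional versions of Gromov's example. For negative Ricci curvature, density theorems were proved by Lohkamp \cite{Loh95}. Limits of spheres with positive scalar curvature were recently studied in \cite{AP26}. A lower curvature bound cannot be added to Theorem \ref{trm_small}, since this would force $M$ to be aspherical \cite{FY91}.

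Several ideas in the proof come from earlier work. Replacing thin tubes around closed geodesics is the idea behind the three-dimensional examples. Our four-dimensional model is suggested by Ivan\v{s}i\'c's five tori in $S^4$ \cite{Iva04} and by Martelli's description of their double branched cover \cite{Mar24}. The slow deformation of the spheres in a large hyperbolic ball is due to Farrell and Jones \cite{FJ89} and is central in Ontaneda's work \cite{Ont20}. We use the Coxeter blocks of Davis \cite{Dav08}, and the shortcuts in the last subsection follow the idea of \cite{FO95}.

Section 2 collects curvature estimates and two operations on manifolds with corners. Section 3 treats the topological condition 3). In Section 4 we prove the key result, Theorem \ref{trm_fill}: every metric on $S^{n-1}$ with $\sec\le\eps$ is the totally geodesic boundary of an $n$-disc with $\sec\le\eps$ and arbitrarily small diameter. In Section 5 we write $M$ as a union of discs and a thin spine, fill in the discs by this result, and finish the proofs.

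\section{Preliminaries}
\subsection{Curvature Estimates}
An upper bound $\sec\le\eps$ with $\eps\ge0$ passes to Riemannian products and to totally geodesic submanifolds. The sectional curvatures of a warped product $dr^2+w(r)^2h$ are convex combinations of
\begin{equation}\label{eq_warp}
-\frac{w''}{w}\qquad\text{and}\qquad\frac{\sec_h-(w')^2}{w^2}.
\end{equation}
From now on $\eps>0$. The first lemma is a special case of local flexibility (cf.\ \cite{BH22}).

\begin{lem}\label{lem_inter}
Let $g_0,g_1$ be metrics with $\sec<\eps$ which agree to first order along a compact submanifold $Z$. Then there is a function $\chi$ of the distance $r$ from $Z$, equal to $1$ near $Z$ and supported arbitrarily close to $Z$, such that $(1-\chi)g_0+\chi g_1$ has $\sec<\eps$.
\end{lem}
\begin{proof}
Choose $0\le\chi\le1$ varying slowly in $\log r$, so that $|r\chi'|+|r^2\chi''|\le b$. The difference $g_1-g_0$ is $O(r^2)$ and its first derivatives are $O(r)$. For a fixed $1$-jet, curvature is affine in the second derivatives. So the new curvature tensor is $(1-\chi)R_0+\chi R_1+O(b+r)$. Take $b$ and the support small.
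\end{proof}

If diameters are irrelevant, metrics are easily extended:

\begin{lem}\label{lem_large}
Let $D$ be a compact manifold, $h$ a metric on $\partial D$ with $\sec\le\eps$, and $\Lambda>0$. Then $D$ has a metric with $\sec\le\eps$ and with a collar isometric to $(\partial D,h)\times[0,\Lambda]$.
\end{lem}
\begin{proof}
Extend $h$ to a metric on $D$ which is a product near $\partial D$, and scale it by a factor $A\ge1$ so large that $\sec\le\eps$. Attach a long collar $dr^2+w^2h$ on which $w$ passes slowly from $A$ to $1$ and then stays constant. Apply \eqref{eq_warp}.
\end{proof}

\subsection{Manifolds with Corners}
Our manifolds with corners have embedded facets. A \emph{face} is a component of an intersection of facets, the whole manifold included. PL structures always come from smooth triangulations. A compact manifold with corners is a \emph{cell} if all its faces are PL balls. An \emph{$n$-simplex} is an $n$-dimensional cell with $n+1$ facets, any $k\le n$ of which meet in exactly one face. By coning over the faces, it is PL homeomorphic to the standard simplex in a face-preserving way.

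We use two classical facts. A collapsible PL manifold is a PL ball \cite{RS72}. A smooth manifold with boundary which is a PL ball is diffeomorphic to the standard disc \cite{Mun60,HM74}.

A Riemannian manifold with corners is \emph{right-angled} if it is locally isometric to products $U\times[0,a)^k$, where $U$ has no boundary.

Let $X,Y$ be right-angled and let $I$ be a finite set of colors. Suppose that some facets of $X$ and of $Y$ are colored, with facets of the same color disjoint. Write $X_i$ and $Y_i$ for the unions of the facets of color $i$, and put
\[
X\bowtie Y\coloneqq\{(x,y)\in X\times Y:\ x\in X_i\text{ or }y\in Y_i\text{ for every }i\in I\}.
\]
This is a union of products of faces. Locally, each color either replaces a factor $[0,a)$ of $X\times Y$ by a point, or replaces a factor $[0,a)^2$ by its two axes, which form an interval. Hence $X\bowtie Y$ is a smooth right-angled manifold of dimension $\dim X+\dim Y-|I|$. Its boundary comes from the uncolored facets. It has $\sec\le\eps$ if $X$ and $Y$ do.

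\subsection{Obtuse Corners}
Call a basis $v_1,\dots,v_k$ of a Euclidean space \emph{obtuse} if $\langle v_i,v_j\rangle\le0$ for $i\ne j$.

\begin{defi}
Let $P$ be a Riemannian manifold with corners. Let $\tau_a\ge0$ be finitely many continuous functions whose zero sets are unions of disjoint facets, each facet occurring once. Call $\tau_a$ \emph{active} at $p$ if $\tau_a(p)\le1$. We say that $P$ is \emph{obtuse} if near every point the functions active there have parallel gradients, with the same Gram matrix as some of the coordinate functions of an obtuse basis.
\end{defi}

Only the values of $\tau_a$ up to $1$ will matter. Fix a smooth convex curve $\Gamma\subset[0,\infty)^2$ which agrees with the two half-axes outside $[0,1)^2$. For obtuse $P$ put
\[
P^\infty\coloneqq\{(p,z):(\tau_a(p),z_a)\in\Gamma\text{ for all }a\},\qquad P^+\coloneqq P^\infty\cap\{z_a\le2\text{ for all }a\}.
\]
These carry the metric induced from the product of $P$ with Euclidean space. The part of $P$ where all $\tau_a\ge1$ is unchanged. On $\{z_a>1\}$ the space $P^\infty$ is the Riemannian product of $\{\tau_a=0\}^\infty$ and $(1,\infty)$.

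\begin{lem}\label{lem_obtuse}
If $P$ is obtuse with $\sec\le\eta$, where $\eta\ge0$, then $P^\infty$ is a smooth manifold with $\sec\le\eta$. Moreover $P^+$ is right-angled. For compact $P$ it is diffeomorphic to $P$ as a manifold with corners.
\end{lem}
\begin{proof}
The active gradients split off a flat factor locally, and the construction affects only this factor. For the curvature bound it thus suffices to show $\sec\le0$ when $P$ is the cone spanned by an obtuse basis.

Normalize the $v_i$ to unit length. Then $P^\infty$ is parametrized by $\sum_i\gamma_i(t_i)$ with unit speed curves $\gamma_i=(\varphi_iv_i,\psi_ie_i)$, where $0\le\varphi_i'\le1$ and $\varphi_i''\ge0$. Let $A$ be the off-diagonal part of $(\langle v_i,v_j\rangle)$ and $D=\operatorname{diag}(\varphi_i')$. The first fundamental form is $G=I+DAD$. It is positive definite and $-DAD$ has nonnegative entries. So $-DAD$ has spectral radius less than $1$, and the Neumann series shows that $G^{-1}$ has nonnegative entries.

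Let $\nu_i$ be the normal component of $\gamma_i''$. Since $\langle\gamma_i'',\gamma_l'\rangle=\varphi_i''(AD)_{il}$, we get for $i\ne j$
\[
\langle\nu_i,\nu_j\rangle=\varphi_i''\varphi_j''\,\bigl(A-ADG^{-1}DA\big)_{ij}\le0 .
\]
The mixed second derivatives of the parametrization vanish. Hence the Gauss equation gives
\[
\langle R(\xi,\zeta)\zeta,\xi\rangle=\sum_{i<j}\langle\nu_i,\nu_j\rangle(\xi_i\zeta_j-\xi_j\zeta_i)^2\le0 .
\]

The splittings on $\{z_a>1\}$ show that $P^+$ is right-angled. Finally let $\tau$ be the first coordinate on $\Gamma$, and choose a diffeomorphism $\kappa\colon\Gamma\cap\{z\le2\}\to[0,\infty)$ which equals $\tau$ where $\tau\ge1$. For $0\le\theta\le1$, consider the tuples $(p,(c_a))$ with $c_a\in\Gamma\cap\{z\le2\}$ and $\tau_a(p)=(1-\theta)\tau(c_a)+\theta\kappa(c_a)$. They form a smooth family of manifolds with corners from $P^+$ to $P$. Ehresmann's theorem applies.
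\end{proof}

A simple Euclidean polyhedron whose edges at each vertex form an obtuse basis is obtuse. Indeed, we can scale affine defining functions of its facets so that simultaneously active ones belong to facets with a common vertex.

\section{The Limit Spaces}
We first show that condition 3) of the Main Theorem is necessary.

\begin{prop}\label{prop_nec}
If length spaces $M_k$ homeomorphic to $M$ converge to a compact length space $X$, then $X$ is $\pi_1$-dominated by $M$.
\end{prop}
\begin{proof}
Fix a finite $r/8$-net $(x_a)$ in $X$. Choose $b\in(r/4,r/2)$ different from the finitely many numbers $\min_x\max_{a\in\sigma}d(x,x_a)$, where $\sigma$ runs over the nonempty sets of indices. The open $b$-balls around the $x_a$ are connected and cover $X$. For large $k$ the $b$-balls around corresponding points of $M_k$ cover $M_k$ and have the same nerve. A partition of unity maps $M_k$ to this nerve. The balls are path-connected, so every edge loop of the nerve is realized by a loop in $M_k$.
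\end{proof}

For the converse we translate 3) into a property of pseudo-metrics on $M$. Let $0<r\le1$. We call a pseudo-metric $\varrho$ on $M$ \emph{$r$-geodesic} if it has the following properties:
\begin{itemize}
\item[a)] Every point has a neighborhood of $\varrho$-diameter at most $r$.
\item[b)] Any two points $x,y$ are joined by a continuous path $\gamma\colon[0,\varrho(x,y)+r]\to M$ with $\varrho(\gamma(s),\gamma(t))\le|s-t|+r$.
\end{itemize}

\begin{prop}\label{prop_pseudo}
Let $X$ be $\pi_1$-dominated by $M$ and $0<r\le1$. Then there is a map $p\colon M\to X$ with $r$-dense image such that $\varrho(x,y)=d(p(x),p(y))$ is $r$-geodesic.
\end{prop}
\begin{proof}
Take a cover as in the definition, with diameters less than $r/4$. Walsh proved that a $\pi_1$-surjective map from a closed connected PL manifold of dimension at least three to a compact connected polyhedron is homotopic to a surjection with connected fibers \cite{Wal75}. Let $f$ be such a surjection from $M$ onto the nerve.

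For a member $U$ of the cover let $U'\subset M$ be the preimage of the open star of the vertex $U$. These sets are nonempty, open and connected, and they have the same nerve as the cover. For each $x$ choose $U$ with $x\in U'$ and a point $p(x)\in U$. Then $p(U')$ lies within $r/4$ of $U$. This gives a) and the density. For b), cover a geodesic from $p(x)$ to $p(y)$ by a chain of sets $U$, beginning and ending with those chosen for $x$ and $y$. Then run through the sets $U'$ at the corresponding times.
\end{proof}

\section{Discs of Small Diameter}
We construct small right-angled simplices, and right-angled cells which contain large hyperbolic balls. Combining the two yields Theorem \ref{trm_fill}.

\subsection{Removing Cone Singularities}
Let $C_a$ be the closed disc of radius $a$ around the tip of the flat cone of angle $3\pi/2$.

\begin{lem}\label{lem_cone}
For all $a,\ell,\eps>0$ there is a metric on $D^2\times[0,\ell]$ with $\sec\le\eps$ and $\diam\le10(a+\ell)$. It agrees with $C_a\times[0,\ell]$ near $\partial D^2\times[0,\ell]$ and is a product with the interval near $D^2\times\{0,\ell\}$.
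\end{lem}
\begin{proof}
Take a round $2$-sphere of curvature less than $\eps$ and a finite $a$-net $N$ in it. Fix a great circle through each pair of points of $N$, and a point $o$ on none of these circles. Remove small discs with boundaries of equal length around $o$ and around the tip of $C_a$, and glue. In polar coordinates the warping function has a convex kink, so it can be smoothed with curvature less than $\eps$. We obtain a disc $B$ which contains all the circles and in which $N$ is $3a$-dense.

In the product $B\times[0,\ell]$ place the circles at distinct heights in $(0,\ell)$. They are closed geodesics and bound disjoint horizontal discs. We will create a shortcut along each of them.

Let $\gamma$ be one of the circles and $L$ its length. Parametrize it by $s\in\R/L\Z$ so that its two distinguished points have opposite parameters. By Lemma \ref{lem_inter} we may assume that a thin tube around $\gamma$ has the flat metric $dr^2+r^2d\theta^2+ds^2$. The $s$-circles are the longitudes determined by the horizontal disc.

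For small $b>0$ take the cylinder $(\R/L\Z)\times[0,b]$ and identify $(s,b)$ with $(-s,b)$. This is a flat disc with two cone points of angle $\pi$. Near one of them replace the warping function, which has slope $1/2$, by a convex one with initial slope $1/3$. We get an orbifold $O$ of curvature at most $0$ with cone points of orders $2$ and $3$. Every point of $O$ is within $2b$ of $\partial O$, and the boundary points $s$ and $-s$ are within $4b$ of each other.

Let $T\subset S^3$ be the exterior of a regular orbit of the circle action $(z_1,z_2)\mapsto(e^{2i\theta}z_1,e^{3i\theta}z_2)$. It is a circle orbibundle over $O$. Choose coordinates $(s,\theta)$ near $\partial T$ in which the $s$-circles are meridians of the removed orbit. Choose a connection form $\omega$ equal to $d\theta$ there. As $c\to0$, the metrics $g_O+c^2\omega^2$ converge smoothly in local covers to $O\times\R$. So they have $\sec<\eps$ for small $c$.

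Replace the tube $\{r\le2c\}$ by $[0,2c]\times\partial T$ with the metric $dr^2+w(r)^2d\theta^2+ds^2$. Here $w$ is convex, equal to $c$ near $0$ and equal to $r$ near $2c$. Attach $T$ at $r=0$. The resulting metric is smooth and has $\sec<\eps$.

The manifold is unchanged relative to its boundary. Indeed, take a ball around $\gamma$ and its horizontal disc. The complement of the tube in it is the connected sum of a ball and a solid torus whose meridians are the $s$-circles. That solid torus and $T$ together form $S^3$.

Do this for all circles, with $b$ and $c$ sufficiently small. All new points are close to old ones, and removing thin tubes changes distances arbitrarily little. Every point is then within $\ell+3a+o(1)$ of $N\times\{0\}$, and any two points of $N\times\{0\}$ are within $2\ell+o(1)$ of each other.
\end{proof}

\subsection{Right-Angled Simplices}
\begin{prop}\label{prop_simplex}
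For every $n\ge3$ and $\eps,\delta>0$ there is a right-angled $n$-simplex $\Delta^n$ with $\sec\le\eps$ and $\diam\le\delta$.
\end{prop}
\begin{proof}
Let $X,Y$ be right-angled simplices of dimensions $p,q$, with one facet $X_1$ and one facet $Y_1$ colored. Then
\[
X\bowtie Y=(X_1\times Y)\cup(X\times Y_1)
\]
has $p+q$ facets. Each nonempty intersection of facets is a ball, or a union of two balls along a common boundary ball. An intersection is empty only if all facets are used. So $X\bowtie Y$ is a $(p+q-1)$-simplex. Every point can be joined to a fixed point of $X_1\times Y_1$ by one path in each factor, so the diameter is at most $2(\diam X+\diam Y)$. As $\Delta^3\bowtie\Delta^q$ has dimension $q+2$, it remains to treat $n=3$ and $n=4$.

\emph{Dimension three.} Glue three flat squares of side $a$ around a vertex. This gives a right-angled triangle $X$ with an interior cone point of angle $3\pi/2$. The $3$-simplex $X\bowtie X$ is flat except along two segments, which have neighborhoods $C_{a/2}\times[0,2a]$. Replace these using Lemma \ref{lem_cone}. The diameter is $O(a)$.

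\emph{Dimension four.} Glue five such squares around a vertex. Smooth the cone point, whose angle exceeds $2\pi$, with curvature at most $0$ and within distance $a/4$. This gives a right-angled pentagon. Take two copies $P,P'$ with edges $e_i,e_i'$, $i\in\Z/5$. Label them so that $e_i$ meets $e_{i\pm1}$ and $e_i'$ meets $e'_{i\pm2}$. The facets of $P\times P'$ are $A_i=e_i\times P'$ and $B_i=P\times e_i'$.

The five squares $A_i\cap B_i$ have disjoint flat neighborhoods $e_i\times e_i'\times[0,a/2)^2$. In each of them remove $[0,a/4)^2$ from the last factor, and glue the two new edges by interchanging the coordinates. This straightens the corner between $A_i$ and $B_i$, so that they form a single facet $F_i$. It creates a singular set with a neighborhood $C_{a/8}\times e_i\times e_i'$. Apply Lemma \ref{lem_cone} to $C_{a/8}\times e_i$ and multiply by $e_i'$. We get a smooth right-angled manifold with $\sec\le\eps$ and diameter $O(a)$. As a PL manifold it is $P\times P'$ with the facets $F_i=A_i\cup B_i$.

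To see that it is a simplex, write intersections as products:
\begin{align*}
F_0F_1&=A_0A_1\cup A_0B_1\cup B_0A_1,\\
F_0F_1F_2&=A_0A_1B_2\cup B_0A_1B_2\cup B_0A_1A_2,\\
F_0F_1F_2F_3&=B_0A_1A_2B_3 .
\end{align*}
These are a pentagon with squares attached along two disjoint edges, an arc of three edges, and a point. Each $F_i$ is a ball, and the five $F_i$ have no common point. All other cases follow from the symmetries $i\mapsto i+1$ and $i\mapsto2i$, the second of which interchanges the pentagons.
\end{proof}

\subsection{Cells Containing Hyperbolic Balls}
\begin{prop}\label{prop_cell}
There is a constant $C=C(n)$ with the following property. For all $R\ge1$ and $\eta>0$ there is a right-angled $n$-cell $Q$ with $\sec\le\eta$, whose interior contains a closed hyperbolic ball $B$ of radius $R$, such that:
\begin{itemize}
\item[1)] The facets can be colored with $n$ colors so that facets of the same color are disjoint.
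\item[2)] Every face has intrinsic diameter at most $CR$.
\item[3)] Every point of $Q\setminus\operatorname{int}B$ is joined to $\partial Q$ in this set by a path of length at most $CR$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: A cusp which becomes polyhedral.} Use coordinates $(x_1,\dots,x_{n-1},s,t)$ on $\R^{n+1}$ and the Lorentz form $|dx|^2-2\,ds\,dt$. For a function $u$ on $\R\times(0,\infty)$, the graph $\Sigma$ of $t=\sum_iu(x_i,s)$ has the induced metric
\[
\sum_i(dx_i-u_x\,ds)^2-\sum_i(2u_s+u_x^2)\,ds^2 ,
\]
where the $i$-th terms are evaluated at $(x_i,s)$. If $u$ is convex and $2u_s+u_x^2<0$, then $\Sigma$ is a convex spacelike hypersurface. It then has $\sec\le0$ by the Gauss equation.

Choose a smooth convex $\psi$ with $\psi'=-1/(2(n-1)s^2)$ for small $s$ and $\psi'=-2$ for large $s$. Let $u$ be the regularized maximum of the convex functions
\[
\frac{x^2}{2s}+\psi(s)\qquad\text{and}\qquad kx-\frac{k^2s}{2}-s\quad(k\in\Z).
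\]
By this we mean the expected maximum after adding to the entries independent copies of a random variable with a smooth even density supported in $[-\frac12,\frac12]$. Entries more than $1$ below the maximum have no effect. The function $u$ is smooth and convex, and its gradient is a convex combination of the gradients of the entries. Each entry satisfies $2u_s+u_x^2<0$, and this is a convex condition on the gradient. So $u$ satisfies it too.

We have $u(-x,s)=u(x,s)$ and $u(x+s,s)=u(x,s)+x+s/2$. Put $y=x/s$. Let $W$ be the group generated by the permutations of the $y_i$ and the reflections $y_i\mapsto k-y_i$, $k\in\Z$. By these identities, $W$ acts on $\Sigma$ through linear Lorentz isometries. It is a reflection group whose chamber $\mathcal C$ is given by $d_0,\dots,d_{n-1}\ge0$, where
\[
d_0=x_1,\qquad d_j=x_{j+1}-x_j\quad(1\le j\le n-2),\qquad d_{n-1}=s/2-x_{n-1}.
\]

For $s\le s_0$, with $s_0$ small, only the first entry matters. There $\Sigma$ has the hyperbolic metric $s^2|dy|^2+ds^2/s^2$. For $s\ge s_1$, with $s_1$ large, only the linear entries matter. There $\Sigma$ is given near $\mathcal C$ by
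\[
t=-(n-1)s+\mu,\qquad\mu=\sum_i\mu_0(x_i-s/2),
\]
where $\mu_0$ vanishes on $(-\infty,-1]$ and $0\le\mu\le n$ on $\mathcal C$.

\emph{Step 2: An obtuse domain.} The hyperplane $t=-(n-1)s$ carries the Euclidean product $\langle\cdot,\cdot\rangle$ with quadratic form $|dx|^2+2(n-1)ds^2$. The gradients $v_j$ of the $d_j$ form an obtuse basis for it. The dual basis vector $w_j$ has $s=2$, $x_i=0$ for $i\le j$, and $x_i=1$ for $i>j$.

Fix a point $q$ in the hyperplane with all $d_j(q)$ very large. For $p\in\mathcal C$ with $s\ge s_1$ put
\[
\tau_j(p)=\langle q-p,w_j\rangle+2\mu(p),
\]
where $p$ is represented by its coordinates $(x,s)$. This is exactly the Lorentz product of $q-p$ with $w_j$, the latter regarded as a vector in the hyperplane. All $\tau_j$ are large at $s=s_1$, and we extend them to $s<s_1$ by large values. Extend them $W$-invariantly to $\Sigma$, and let $P=\{\tau_j\ge0\text{ for all }j\}$. The function $s$ is bounded on $P$.

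We claim that $P$ is obtuse. Let $p\in P\cap\mathcal C$ with $\tau_j(p)\le1$. From $q-p=\sum_l(\tau_l-2\mu)v_l$ and $\langle v_l,v_j\rangle\le0$ for $l\ne j$, we see that $d_j(q)-d_j(p)$ is bounded above by a constant depending only on $n$. Hence $d_j(p)>1$. Therefore the stabilizer of $p$ in $W$ fixes $w_j$, and the formula for $\tau_j$ as a Lorentz product holds on a full neighborhood of $p$.

Near $p$ the terms of $\mu$ with $i\le j$ vanish, and the other terms are invariant under translation by $w_j$. So $w_j$ is a constant vector field tangent to $\Sigma$ there, and $\tau_j$ has the parallel gradient $-w_j$. As the $w_j$ are dual to an obtuse basis, the claim follows. By Lemma \ref{lem_obtuse}, $P^+$ has $\sec\le0$. The group $W$ acts on it isometrically.

\emph{Step 3: A compact piece.} For a large integer $m$, let $Q_0$ be the part of $P^+$ where $y\in[0,m]^{n-1}$ and $s\ge1/m$. The hyperbolic region is the upper half-space model with height $1/s$. So we can choose $m\le Ce^{2R}$ such that $Q_0$ contains a ball $B$ of radius $R$ at distance at least $2$ from its boundary.

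We check that $Q_0$ is a cell. The deformation in Lemma \ref{lem_obtuse} preserves the walls of the chambers, so we may consider $P$ in place of $P^+$. Replacing $\mu$ by $\theta\mu$, $0\le\theta\le1$, keeps the hypersurfaces $\tau_j=0$ transverse to each other and to the walls. Indeed, the vectors $w_j$ with active $\tau_j$ annihilate $d\mu$ and are tangent to the walls through the point. So we may also assume $\mu=0$.

Now $P\cap\mathcal C$, completed by the origin, is a polytope with $2n$ facets in disjoint pairs $\{d_j=0\}$, $\{\tau_j=0\}$. It is thus a combinatorial cube. We cut off its vertex at the origin and glue copies according to the triangulation of $[0,m]^{n-1}$ by chambers. Hence $Q_0$ is PL homeomorphic to $[0,m]^{n-1}\times[0,1]$, with one end divided into the dual cells of this triangulation. So it is a cell.

Near $s=1/m$ the metric is $dr^2+w^2|dy|^2$ with $w$ exponential. Replace $w$ by a convex function which is constant near this facet, without changing it near $B$. The remaining new facets $y_i\in\{0,m\}$ are fixed by commuting reflections. They are totally geodesic and orthogonal to the other facets. In Fermi coordinates along such a facet $Z$, the metric agrees to first order with $dr^2+g|_Z$. Apply Lemma \ref{lem_inter} to these facets in turn. This respects the other reflections and the product structures already present. It makes $Q_0$ right-angled with $\sec<\eta$.

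The faces of $Q_0$ coming from $\partial P^+$ have uniformly bounded diameter, by periodicity. So do those in $\{s=1/m\}$. In any other face, every point reaches $\{s=1/m\}$ by a path of length $O(\log m)$, which is vertical in the hyperbolic region. This gives 2) for $Q_0$. For 3), move vertically up or down, away from $B$.

\emph{Step 4: The coloring.} Let $r_F$ denote the distance from a facet $F$ of $Q_0$, and let $b>0$ be very small. Truncate each face of codimension $k\ge1$ by imposing, near that face,
\[
\sum_Fr_F\ge b(1+2+\dots+k),
\]
where $F$ runs over the $k$ facets containing it. Call the result $Q_1$.

Locally $Q_1$ is the product of a piece of a face with a simple polyhedron in some $\R^k$. The vertices of this polyhedron are the permutations of $b(1,\dots,k)$. The edge directions at $b(1,\dots,k)$ are $e_j-e_{j+1}$ for $j<k$ and $e_k$, which form an obtuse basis. So $Q_1$ is obtuse, for defining functions scaled by a large factor.

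The faces of $Q_1$ are products of truncated faces of $Q_0$ with small permutohedra. Two facets meet only if the corresponding faces of $Q_0$ are nested, so the codimension $k$ gives a coloring as in 1). Put $Q=Q_1^+$. For small $b$ and thin active regions, this step changes the bounds in 2) and 3) by at most a constant depending on $n$.
\end{proof}

\subsection{Filling Spheres}
\begin{trm}\label{trm_fill}
Let $n\ge3$, let $h$ be a metric on $S^{n-1}$ with $\sec\le\eps$, and let $\delta>0$. Then there is a metric on $D^n$ with $\sec\le\eps$ and $\diam\le\delta$ which is a product of $h$ with an interval near the boundary.
\end{trm}
\begin{proof}
Join $h=h_0$ to the unit round metric $h_1$ by a path $h_\theta$ which is constant near its ends. On $[R-T,R]\times S^{n-1}$ consider the metric
\[
dt^2+\sinh^2(t)\,h_{(t-R+T)/T}.
\]
Its sectional curvatures are $-1+O(1/T)+O(e^{-(R-T)})$, with constants depending only on the path. Fix $T$ so large that they are negative for all $R\ge2T$.

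Put $\lambda=\sinh(R-T-1)$. Continue the metric over $[R-T-2,R-T]$ as $dt^2+w^2h$, where $w\ge\lambda$ is a convex smoothing of $\max(\lambda,\sinh t)$. We obtain an annulus $\mathcal A$ of width $T+2$, with $\sec\le\eps/\lambda^2$ by \eqref{eq_warp}. It is a product over $\lambda^2h$ near one end, and agrees with a hyperbolic ball of radius $R$ near the other.

Take $Q$ from Proposition \ref{prop_cell} with $\eta=\eps/\lambda^2$. Take $\Delta^n$ from Proposition \ref{prop_simplex} with $\sec\le\eta$ and $\diam\le1$. Color $n$ of its facets with the $n$ colors of $Q$, and let $o$ be their common vertex. Then
\[
D\coloneqq Q\bowtie\Delta^n
\]
is a smooth $n$-manifold with $\sec\le\eta$ and with a product collar along its boundary.

The manifold $D$ consists of $Q\times\{o\}$ and pieces $F\times\Delta_F$. Here $F$ is a face of $Q$ of codimension $k\ge1$, and $\Delta_F$ is a $k$-dimensional face of $\Delta^n$ containing $o$. Collapse each piece from the product of $F$ with the facet of $\Delta_F$ opposite to $o$, in order of decreasing dimension. This collapses $D$ to $Q$. So $D$ is a PL ball and hence diffeomorphic to $D^n$. Its double is a standard sphere.

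From a point of $F\times\Delta_F$ we can move within the factor $F$ to a vertex $v$ of $Q$. Within $\{v\}\times\Delta^n$ we can then reach both $\partial D$ and $Q\times\{o\}$. So $\diam D=O(R)$. By Proposition \ref{prop_cell}\,3), every point of $D\setminus\operatorname{int}B$ is joined to $\partial D$ in this set by a path of length $O(R)$.

In the double of $D$ replace one copy of $B$ by $\mathcal A$. The result is the complement of a smooth ball in $S^n$. By the disc theorem it is diffeomorphic to $D^n$, compatibly with the parametrization of its boundary. Every point is within $O(R)$ of the unchanged copy of $D$, so the diameter is $O(R)$.

Finally divide all lengths by $\lambda$. The boundary metric becomes $h$, we have $\sec\le\eps$, and the diameter is $O(R)/\sinh(R-T-1)$. This tends to $0$ as $R\to\infty$.
\end{proof}

\section{Approximation of Length Spaces}
We remove many discs from $M$ and give the remainder a metric in which every point is close to the boundary. The models for this metric are permutohedra.

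\subsection{Permutohedra}
For a finite nonempty set $\sigma$ let $E_\sigma$ be the space $\R^\sigma$ modulo constants. We identify it with the Euclidean space of vectors with sum zero. For $\emptyset\ne\alpha\subsetneq\sigma$ let $e_\alpha$ be the class of the indicator function of $\alpha$, and put
\[
\tau_\alpha(p)=5|\alpha||\sigma\setminus\alpha|-\langle p,e_\alpha\rangle .
\]
The inequalities $\tau_\alpha\ge0$ define the permutohedron $\Pi_\sigma$, whose vertices are the permutations of $(10,20,\dots,10|\sigma|)$. The edges at a vertex point along a system of simple roots and so form an obtuse basis. With $\tau_\emptyset=\tau_\sigma=0$ we have
\[
\tau_\alpha+\tau_\beta=\tau_{\alpha\cap\beta}+\tau_{\alpha\cup\beta}+10|\alpha\setminus\beta||\beta\setminus\alpha| .
\]
So the sets active at a point form a chain, and $\Pi_\sigma$ is obtuse. The facet $\tau_\alpha=0$ is the orthogonal product $\Pi_\alpha\times\Pi_{\sigma\setminus\alpha}$. The functions $\tau_\beta$ with $\beta$ nested with $\alpha$ restrict to the corresponding functions of the factors.

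\begin{lem}
The map $\Pi_\sigma^\infty\to E_\sigma$, $(p,z)\mapsto p+\sum_\alpha z_\alpha e_\alpha$, is a diffeomorphism.
\end{lem}
\begin{proof}
A tangent vector $(\dot p,\dot z)$ satisfies $\langle\dot p,e_\alpha\rangle\dot z_\alpha\ge0$ for all $\alpha$, by the monotonicity of $\Gamma$. If it lies in the kernel, then $|\dot p|^2=-\sum_\alpha\dot z_\alpha\langle\dot p,e_\alpha\rangle\le0$. So $\dot p=0$. Then $\dot z=0$, since the $e_\alpha$ of a chain are linearly independent. The map is also proper, so it is a covering of a vector space by a connected manifold.
\end{proof}

We transport the metric and the functions $z_\alpha$ to $E_\sigma$. Thus $E_\sigma$ has a metric $g_\sigma$ with $\sec\le0$, and
\[
K_\sigma\coloneqq\{z_\alpha\le2\text{ for all }\alpha\}
\]
is diffeomorphic to $\Pi_\sigma$. The sets $\alpha$ with $z_\alpha>0$ at a point form a chain. Call a map a \emph{product projection} if it is locally the projection of a Riemannian product onto a factor. The splitting of $\Pi_\sigma^\infty$ on $\{z_\alpha>1\}$ gives the following facts on this set:
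\begin{itemize}
\item[(P1)] The restriction map $E_\sigma\to E_\alpha$ and $z_\alpha$ together form a product projection to $(E_\alpha,g_\alpha)\times\R$. For $\beta\subsetneq\alpha$ the function $z_\beta$ is pulled back from $E_\alpha$.
\item[(P2)] Every coordinate in $\alpha$ is larger than every coordinate outside $\alpha$, and $dz_\alpha(e_\alpha)=1$.
\end{itemize}

\subsection{Approximation of Weighted Graphs}
\begin{prop}\label{prop_graph}
Let $g_0$ be a Riemannian metric on $M$ with distance $d_0$. Let $\eta>0$ be sufficiently small and let $(p_i)_{i\in V}$ be a maximal $\eta$-separated set. Then $M$ is covered by closed sets $Z_i\subset B(p_i,2\eta)$ with the following property.

Let $G$ be the intersection graph of the $Z_i$. Given weights $a_i>0$, let $d_G$ be the path metric of $G$ in which the edge $ij$ has length $a_i+a_j$. Then for all $\eps,\delta>0$ there is a Riemannian metric $g$ on $M$ with $\sec\le\eps$ and
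\[
|d_g(x,y)-d_G(i,j)|\le a_i+a_j+\delta\qquad(x\in Z_i,\ y\in Z_j).
\]
\end{prop}
\begin{proof}
\emph{Step 1: Handles.} Let $f_i$ be a smooth function equal to $c_i-d_0(\cdot,p_i)^2$ on $B(p_i,2\eta)$ and at most $c_i-4\eta^2$ elsewhere. By Sard's theorem we can choose very small constants $c_i$ such that $0$ is a regular value of $(f_i)_{i\in\sigma}\colon M\to E_\sigma$ for every nonempty $\sigma\subset V$. Let $u_\sigma$ be $A$ times this map, where $A$ is large. Then $u_\sigma$ is a submersion over a neighborhood of $K_\sigma$, and it misses $K_\sigma$ if $|\sigma|>n+1$. In particular $u_V$ misses $K_V$.

Write $z_\sigma$ for $z_\sigma\circ u_V$. For $\emptyset\ne\sigma\subsetneq V$ define
\[
H_\sigma=\{z_\sigma\ge2,\ z_\alpha\le2\text{ for all }\alpha\subsetneq\sigma\},\qquad\partial'H_\sigma=H_\sigma\cap\{z_\sigma=2\}.
\]
By (P1) we have $H_\sigma=\{z_\sigma\ge2\}\cap u_\sigma^{-1}(K_\sigma)$. Every point has some $z_\beta>2$ and lies in $H_\beta$ for the smallest such $\beta$. So these handles cover $M$, and $\partial'H_\sigma$ is covered by the $H_\beta$ with $\beta\supsetneq\sigma$. Two distinct handles meet only if their sets are nested, say $\sigma\subsetneq\beta$, and then they meet in $\partial'H_\sigma$.

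At a point of $\partial'H_\sigma\cap H_\beta$, the map $(u_\sigma,z_\sigma)$ is the composition of $u_\beta$ with a product projection. It is therefore a submersion. So $u_\sigma\colon H_\sigma\to K_\sigma$ is a fiber bundle. Its fiber is a compact manifold $D_\sigma$, and its fiberwise boundary is $\partial'H_\sigma$. The same holds over a slightly larger contractible open neighborhood $K_\sigma'$ of $K_\sigma$.

By (P2), on $H_\sigma$ the functions $f_i$ with $i\in\sigma$ differ from $\max_jf_j$ by $O(1/A)$. So $Z_i\coloneqq\bigcup_{\sigma\ni i}H_\sigma$ lies in $B(p_i,2\eta)$. Distinct $i,j$ are adjacent in $G$ exactly if they both belong to some $\sigma$ with $H_\sigma\ne\emptyset$.

\emph{Step 2: The handles $H_i\coloneqq H_{\{i\}}$ are discs.} By (P2), $H_i$ lies in the cell $\{f_i\ge f_j\text{ for all }j\}$. Let $\xi_0$ be the gradient of $d_0(\cdot,p_i)^2$. At points of the cell where $f_i=f_j$ we have $\xi_0(f_i-f_j)<0$. For $c_i=c_j=0$ this holds because the geodesics to $p_i$ and $p_j$ have different directions, and it persists for small constants.

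By transversality and a partition of unity, there is a field $\xi_1$ near the boundary of the cell with $\xi_1(f_i-f_j)=-1$ whenever $f_i-f_j$ is small. Interpolate in a thin collar to get a field $\xi$ equal to $\xi_1$ near the boundary and to $\xi_0$ outside the collar. In the collar, $\min_{j\ne i}(f_i-f_j)$ strictly decreases along $\xi$. So the backward flow of $\xi$ contracts the cell to $p_i$.

For large $A$ the boundary $\partial H_i$ lies where $\xi=\xi_1$, and (P1), (P2) give $dz_{\{i\}}(\xi)=-A$ there. Thus $\xi$ points out of $H_i$ along its boundary. So $H_i$ is a small ball around $p_i$ with a collar attached.

\emph{Step 3: The spine.} Let $S_k$ be the union of the $H_\sigma$ with $|\sigma|\ge k$. Fix a small $b>0$ and a large $\Lambda$. By descending induction on $k\ge2$ we construct a metric with $\sec\le\eps$ on a neighborhood of $S_k$, such that near each $H_\beta$ with $|\beta|\ge k$ the map $u_\beta$ is a product projection to $(E_\beta,b^2g_\beta)$. We begin with $S_{n+2}=\emptyset$.

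Suppose the metric is given near $S_{k+1}$, and let $|\sigma|=k$. By (P1), the map $(u_\sigma,z_\sigma)$ is a product projection near $\partial'H_\sigma$. It is proper over $K_\sigma'\times J$, for $K_\sigma'$ small enough and a short interval $J$ around $2$. This base is simply connected. So a neighborhood of $\partial'H_\sigma$ is a global Riemannian product
\[
K_\sigma'\times J\times(\partial D_\sigma,h),\qquad\sec_h\le\eps .
\]

This trivialization extends over the whole handle, after shrinking $J$. To see this, extend its flat connection to a connection of the bundle, and use parallel transport along a contraction of $K_\sigma'$. Extend $h$ over $D_\sigma$ by Lemma \ref{lem_large}, with a collar of length $\Lambda$, and give $K_\sigma'\times D_\sigma$ the product metric. The handles with $|\sigma|=k$ are disjoint and meet $S_{k+1}$ only in $\partial'H_\sigma$. This completes the induction.

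The spine $S\coloneqq S_2$ is the complement of the interiors of the discs $H_i$. By (P1) its metric is a product near each $\partial H_i$. Let $x\in H_\sigma=K_\sigma\times D_\sigma$ with $|\sigma|\ge2$, and let $i\in\sigma$. Moving in the factor $K_\sigma$, we reach $\partial H_i$ from $x$ by a path of length $O(b)$. The constant depends only on $n$.

We claim that $\partial H_i$ and $\partial H_j$ have distance at least $\Lambda/n$ in $S$ if $i,j$ are distinct and not adjacent. Along with the metric, define a function $\varphi_j$ which on each $H_\sigma\subset S$ depends only on the factor $D_\sigma$. On $\partial'H_\sigma$ it is already defined. It is independent of the factor $K_\sigma$ there, since the directions of $K_\sigma$ are tangent to the factor $K_\beta$ in each $H_\beta$ with $\beta\supsetneq\sigma$. Interpolate linearly across the collar of $D_\sigma$ to a constant, and use this constant on the rest of $D_\sigma$. The constant is $1$ if $j\in\sigma$ and $0$ otherwise.

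By induction, $\varphi_j$ is $n/\Lambda$-Lipschitz and equals $1$ on $H_\sigma$ if $j\in\sigma$. It vanishes on $H_\sigma$ unless $\sigma\cup\{j\}\subset\beta$ for some nonempty $H_\beta$. So $\varphi_j=1$ on $\partial H_j$ and $\varphi_j=0$ on $\partial H_i$. This proves the claim.

\emph{Step 4: Filling.} To each sphere $\partial H_i$ attach a product collar of length $a_i$, followed by a disc $\widehat H_i$ from Theorem \ref{trm_fill} with diameter at most $b$. We identify their union with $H_i$, extending the identity on the boundary. This gives a smooth metric $g$ on $M$ with $\sec\le\eps$.

Every point of $Z_i$ is within $a_i+O(b)$ of $\widehat H_i$. For adjacent $i,j$ the discs $\widehat H_i,\widehat H_j$ are within $a_i+a_j+O(b)$ of each other. Hence
\[
d_g(\widehat H_i,\widehat H_j)\le d_G(i,j)+O(|V|b)\qquad\text{for all }i,j .
\]
Conversely, consider a path between two different discs $\widehat H_i,\widehat H_j$ which meets no other one. It crosses both collars, so its length is at least $a_i+a_j$. If $i,j$ are not adjacent, its length is at least $\Lambda/n$, as we see by projecting all collars to $\partial S$. For $\Lambda/n>\diam(G,d_G)$ it follows that $d_g(\widehat H_i,\widehat H_j)\ge d_G(i,j)$ for all $i,j$. Now take $b$ small.
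\end{proof}

\subsection{The General Case}
It remains to choose the weights. In this subsection $C$ denotes constants depending only on $n$.

\begin{prop}\label{prop_appr}
Let $\varrho$ be an $r$-geodesic pseudo-metric on $M$ and $\eps>0$. Then there is a Riemannian metric $g$ on $M$ with $\sec\le\eps$ and $|d_g-\varrho|\le Cr$.
\end{prop}
\begin{proof}
By property a) and compactness, there is a Riemannian metric $g_0$ such that $d_0\le1$ implies $\varrho\le r$. Then $\varrho\le d_0+r$.

Let $N$ be a finite $r$-net for $d_0$. For each pair of points of $N$ take a path as in b), and move it by less than $r$ with respect to $d_0$. Since $n\ge3$, we can make these paths disjoint smooth embedded arcs which miss $N$. Each of them satisfies $\varrho(\gamma(s),\gamma(t))\le|s-t|+3r$.

There is a $\theta>0$ with the following property. Whenever $x\in N$ and $d_0(w,x)\le r$, some path of $g_0$-length at most $3r$ joins $w$ to $x$ and meets the $\theta$-neighborhood of the arcs at most in an initial geodesic segment, along which the distance from the arcs grows with unit speed. Indeed, first leave a fixed thin tubular neighborhood of the arcs along a normal geodesic. Outside that neighborhood use general position and compactness.

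Apply Proposition \ref{prop_graph} with $\eta$ much smaller than $r$, $\theta$ and the distances between the arcs. To each arc $\gamma$ we assign a \emph{chain} in $G$. If $Z_i$ meets $\gamma$, put $T(i)=\max\{t:\gamma(t)\in Z_i\}$. Begin with an index $i_0$ such that $\gamma(0)\in Z_{i_0}$. Let $i_{k+1}$ be a neighbor of $i_k$ with the largest value of $T$, and stop when the end of $\gamma$ is reached.

The values $T(i_k)$ strictly increase, and by maximality only consecutive vertices of the chain are adjacent. For small $\eta$, both $T(i_0)$ and the increments are at most $r$. Moreover, different chains are disjoint and not adjacent. Put
\[
a_{i_0}=r/2,\qquad a_{i_k}=\tfrac12\bigl(T(i_k)-T(i_{k-1})\bigr)\quad(k\ge1).
\]
A vertex outside the chains is \emph{insulating} if it is adjacent to a chain, and \emph{ordinary} otherwise. Give insulating vertices the weight $7r$ and ordinary vertices the weight $2\eta$.

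\emph{Lower bound.} Take a path in $G$ and delete the edges with an insulating endpoint. Each remaining piece lies in one chain, or consists of ordinary vertices, or is a single insulating vertex. For every piece, the $\varrho$-distance between the points $p_i$ at its ends is at most its length plus $6r$. For chains this follows from the choice of the weights. For ordinary pieces it follows from $\varrho\le d_0+r$, because adjacent points have $d_0$-distance at most $4\eta$. Each deleted edge has length at least $7r$ and spans $\varrho$-distance at most $r$. Summing up gives
\[
\varrho(p_i,p_j)\le d_G(i,j)+6r .
\]

\emph{Upper bound.} For small $\eta$ the cover $(Z_i)$ has multiplicity bounded in terms of $n$ on all balls of radius $20\eta$. So one of the paths from $w$ to $x\in N$ chosen above meets at most $Cr/\eta$ of the $Z_i$. At most $C$ of these are not ordinary. Hence the vertices whose sets contain $w$ and $x$ have $d_G$-distance at most $Cr$.

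This applies in particular to the endpoints of the arcs. The chain for a pair $x,y\in N$ has length at most $\varrho(x,y)+2r$. It follows that $d_G(i,j)\le\varrho(p_i,p_j)+Cr$ for all $i,j$.

All weights are at most $7r$, and $\varrho(x,p_i)\le r$ for $x\in Z_i$. So Proposition \ref{prop_graph} with $\delta=r$ gives the required metric.
\end{proof}

\begin{proof}[Proof of Theorems \ref{trm_small} and \ref{trm_dense}]
The zero pseudo-metric is $r$-geodesic for every $r\in(0,1]$. So is every length metric inducing the topology of $M$. Apply Proposition \ref{prop_appr} with $Cr\le\eps$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Clearly 2) implies 1), and 1) implies 3) by Proposition \ref{prop_nec}. Assume 3). Apply Proposition \ref{prop_pseudo} and Proposition \ref{prop_appr} with $r=\eps=1/k$. We obtain a metric $g_k$ with $\sec\le1/k$ and a map $(M,g_k)\to X$ with $1/k$-dense image and distortion at most $C/k$. Hence $(M,g_k)$ converges to $X$.
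\end{proof}

\end{document}
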